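\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}
\title{On the converse of Hartshorne's connectedness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A local ring containing a field that is the reduction of a Cohen-Macaulay ring has highest Lyubeznik number $1$. For two-dimensional graded rings this says that a projective curve is connected, and it is an old problem whether every connected curve is a set-theoretic complete intersection. We prove that the answer is negative for weighted projective spaces in characteristic $0$. Every smooth projective curve embeds in the smooth locus of $\PP(1,2,2,3)$ so that it is not the intersection of two surfaces, and does not even support an arithmetically Cohen-Macaulay scheme. The obstruction is the trace of a $2$-form. We also prove that this obstruction comes from the embedding: a reduced equidimensional quotient of a regular local ring containing a field is the reduction of an $S_2$ ring if and only if all its localizations have highest Lyubeznik number $1$.
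\end{abstract}

\maketitle

\section{Introduction}
All rings in this paper are commutative and Noetherian. Let $A=R/I$ be a $d$-dimensional quotient of an $n$-dimensional regular local ring $R$ that contains a field and has residue field $\kappa$. The highest Lyubeznik number of $A$, introduced in \cite{l1}, is
$$\lambda_{d,d}(A)=\dim_\kappa \Ext^d_R(\kappa,H^{n-d}_I(R)).$$
The Hochster-Huneke graph of a local ring \cite{hh} has one vertex for each minimal prime of maximal dimension, two such primes being adjacent when their sum has height one. The two notions are related by a theorem of Zhang, which is due to Lyubeznik \cite{l3} in positive characteristic.

\begin{theorem}[Main Theorem in \cite{z}]\label{zhang}
The Hochster-Huneke graph of $\widehat{\hat A^{sh}}$ has exactly $\lambda_{d,d}(A)$ connected components.
\end{theorem}

Hartshorne's connectedness theorem \cite{h1} can therefore be stated as follows: if $\sqrt J=\sqrt I$ and $R/J$ is Cohen-Macaulay, then $\lambda_{d,d}(A)=1$. This applies in particular when $I$ is a set-theoretic complete intersection. In this paper we study the converse.

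When $d\geq 3$ there are further obstructions; see for instance \cite{sw1}. The critical case is $d=2$. If $A$ is equidimensional of dimension $2$ and $\lambda_{2,2}(A)=1$, then $H^i_I(R)=0$ for all $i\neq n-2$ by the second vanishing theorem \cite[2.9]{hl}. So the vanishing of local cohomology imposes no further condition, and one is led to the following question.

\begin{question}\label{q}
Let $R$ be a positively graded polynomial ring over an algebraically closed field, and let $I$ be a homogeneous prime ideal of height $c$ with $\dim R/I=2$. Is $I$ the radical of an ideal generated by $c$ homogeneous elements? Is it at least the radical of a homogeneous ideal $J$ such that $R/J$ is Cohen-Macaulay?
\end{question}

For the standard grading the first part is the classical problem on curves in projective space; see \cite{d} for recent work on the first open case, the rational quartic. In characteristic $p>0$ the answer is positive for monomial curves, by Hartshorne \cite{h2} and Moh \cite{m}. In characteristic $0$, Thoma \cite{t} showed that smooth monomial curves in $\PP^3$ of degree at least $4$ are not defined by two \emph{bi}homogeneous equations, and lower bounds for other multigradings are given in \cite{kt}. As far as we know, no irreducible curve has been shown to give a negative answer for a grading by the integers. Our main result provides such curves.

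\begin{mainthm}
Let $k$ be an algebraically closed field of characteristic $0$, let $c,m\geq 2$, and let $R=k[x,y,z_1,\dots,z_c]$ with
$$\deg x=1,\qquad \deg y=2m-1,\qquad \deg z_i=m.$$
Every smooth irreducible projective curve $C$ has a closed embedding into the smooth locus of $\Proj R$ whose homogeneous prime ideal $I$ has the following property: there is no homogeneous ideal $J$ such that $\sqrt J=I$ and $R/J$ is Cohen-Macaulay. In particular, $C$ is not the intersection of $c$ hypersurfaces.
\end{mainthm}

For $c=m=2$ the ambient space is $\PP(1,2,2,3)$. The embeddings we use are general ones. If singular curves are allowed, the simplest example is $R/I=k[a,ab,b^2,b^3]$ with $\deg a=\deg b=1$, and this one is defined by two homogeneous equations in every positive characteristic (Example \ref{ex}).

We do not settle Question \ref{q} for the standard grading. In that case our method only restricts the shape of the equations (Theorem \ref{proj}).

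The Main Theorem rests on the following invariant.

\begin{definition}\label{def}
Let $k$ be a field of characteristic $0$ and let $c\geq 2$. Let either $R=k[x,y,z_1,\dots,z_c]$ and $P=k[x,y]$, or $R=k[[x,y,z_1,\dots,z_c]]$ and $P=k[[x,y]]$. Put $\fn=(x,y)P$. Let $I\subset R$ be a prime ideal such that $A=R/I$ is a module-finite extension of $P$, and let $K\subseteq L$ be the fraction fields of $P$ and $A$. The derivations $\partial_x,\partial_y$ of $K$ extend uniquely to $L$. We set
$$\tau(A)=\Tr_{L/K}\big(\partial_xz_1\,\partial_yz_2-\partial_yz_1\,\partial_xz_2\big)\in K.$$
\end{definition}

In other words, the trace of $dz_1\wedge dz_2$ is $\tau(A)\,dx\wedge dy$. We reserve the notation $\partial/\partial x$ for the usual partial derivative on $R$, which kills $y$ and all the $z_i$.

\begin{theorem}\label{trace}
In the situation of Definition \ref{def}, let $J$ be an ideal such that $\sqrt J=I$ and $R/J$ is Cohen-Macaulay. Then $\tau(A)\in P_\fn$. If $\tau(A)$ is a unit of $P_\fn$, then:
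\begin{enumerate}
\item there is $f\in J$ with $\partial f/\partial x\notin J+\fn R$;
\item $J$ is not stable under any automorphism $x\mapsto\zeta x$, $y\mapsto \xi y$, $z_i\mapsto z_i$, where $\zeta,\xi\in k$ are roots of unity and $\zeta\neq 1$.
\end{enumerate}
\end{theorem}

A homogeneous ideal as in the Main Theorem is stable under such an automorphism, with $\zeta$ a primitive $m$-th root of unity. So the Main Theorem will follow once we find embeddings with $\tau(A)\neq0$.

The tools behind Theorem \ref{trace} are known. Traces of differential forms for finite flat extensions are studied in \cite{li}, and the matrix expression we use for the trace is the symplectic form on the Hilbert scheme of points in the plane \cite{n}. The defects of K\"ahler differentials on toric singularities have been used in $K$-theory \cite{chww}. Our contribution is the application to Question \ref{q}, and we prove directly what we need about traces.

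Theorem \ref{trace} also has a consequence in which no grading appears.

\begin{theorem}\label{local}
Let $k$ be an algebraically closed field of characteristic $0$, and let
$$Q=k[[X,Y,Z,u,v]]/(XY-Z^2),\qquad \fp=(Y-v^3,\ Z-uv,\ u^2-Xv).$$
Then $\fp$ is a prime of height $2$ and $H^i_\fp(Q)=0$ for $i\neq 2$, but $\fp$ is not the radical of an ideal generated by two elements. However, $Q$ has a module-finite regular extension $S$ in which $\fp S$ is generated by two elements up to radical.
\end{theorem}

Finally, we show that the converse of Hartshorne's theorem does hold, in every dimension and every characteristic, if the nilpotent structure need not lie in the given ambient space.

\begin{theorem}\label{intrinsic}
Let $R$ be a regular local ring containing a field, and let $A=R/I$ be reduced and equidimensional. The following are equivalent.
\begin{enumerate}
\item[(a)] $\lambda_{e,e}(A_\fp)=1$ for every prime $\fp$ of $A$, where $e=\dim A_\fp$.
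\item[(b)] There is a module-finite $R$-algebra $B$ that satisfies Serre's condition $S_2$ and has $B_{\mathrm{red}}\cong A$ as an $R$-algebra.
\item[(c)] There is a $B$ as in \textup{(b)} that is isomorphic to its canonical module.
\end{enumerate}
\end{theorem}

Thus the local ring at the vertex of each cone in the Main Theorem is the reduction of a Gorenstein ring.

We prove Theorem \ref{trace} in Section 2 and Theorem \ref{intrinsic} in Section 3. The Main Theorem and Theorem \ref{local} are deduced from Theorem \ref{trace} in Section 4.

\section{Proof of Theorem \ref{trace}}
In this section we keep the notation of Definition \ref{def}, and $J$ is an ideal such that $\sqrt J=I$ and $B=R/J$ is Cohen-Macaulay. A subscript $\fn$ denotes localization at $P\setminus\fn$.

Since $A$ is finite over $P$ and $I/J$ is nilpotent, $B$ is finite over $P$. The maximal ideals of $B$ over $\fn$ have height $2$, because $A$ is a two-dimensional domain that is either affine or local. The elements $x,y$ form a system of parameters at each of them, so they form a regular sequence on $B_\fn$. Hence $B_\fn$ is a free $P_\fn$-module.

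The vector space $B/\fn B$ is spanned by monomials in $z_1,\dots,z_c$. We fix such monomials $e_1,\dots,e_N$ that form a basis of it. By Nakayama's lemma they form a basis of $B_\fn$ over $P_\fn$. Let $U,V\in M_N(P_\fn)$ be the matrices of multiplication by $z_1$ and $z_2$ in this basis. They commute.

Let $\bar K$ be an algebraic closure of $K$. The derivations $\partial_x,\partial_y$ extend uniquely to $\bar K$, and we apply them to matrices entrywise. For $F,G\in M_N(\bar K)$ we put
$$\omega(F,G)=\tr\big(\partial_xF\cdot\partial_yG-\partial_yF\cdot\partial_xG\big).$$
Theorem \ref{trace} will follow from three propositions.

\begin{proposition}\label{p1}
$\omega(U,V)=\ell\,\tau(A)$ for some integer $\ell\geq 1$.
\end{proposition}

\begin{proposition}\label{p2}
If $\partial f/\partial x\in J+\fn R$ for all $f\in J$, then the entries of $\partial_xU$ and $\partial_xV$ lie in $\fn P_\fn$.
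\end{proposition}

\begin{proposition}\label{p3}
If $J$ is stable under an automorphism as in Theorem \ref{trace}\textup{(2)}, then $\partial f/\partial x\in J+\fn R$ for all $f\in J$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{trace}]
The derivations $\partial_x,\partial_y$ preserve $P_\fn$, so $\omega(U,V)\in P_\fn$. As $k$ has characteristic $0$, Proposition \ref{p1} gives $\tau(A)\in P_\fn$. If (1) fails, then $\omega(U,V)\in\fn P_\fn$ by Proposition \ref{p2}, so $\tau(A)$ is not a unit. By Proposition \ref{p3}, (1) implies (2).
\end{proof}

We now prove the three propositions. The first one needs a lemma.

\begin{lemma}\label{gauge}
If $F,G\in M_N(\bar K)$ commute and $g\in GL_N(\bar K)$, then
$$\omega(g^{-1}Fg,\,g^{-1}Gg)=\omega(F,G).$$
\end{lemma}

\begin{proof}
Put $\alpha=(\partial_xg)g^{-1}$ and $\beta=(\partial_yg)g^{-1}$. Then
$$\partial_x(g^{-1}Fg)=g^{-1}(\partial_xF+[F,\alpha])g,\qquad \partial_y(g^{-1}Fg)=g^{-1}(\partial_yF+[F,\beta])g,$$
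and similarly for $G$. So the difference of the two sides is $T_1+T_2+T_3$, where
\begin{align*}
T_1&=\tr\big([F,\alpha]\,\partial_yG-\partial_yF\,[G,\alpha]\big),\\
T_2&=\tr\big(\partial_xF\,[G,\beta]-[F,\beta]\,\partial_xG\big),\\
T_3&=\tr\big([F,\alpha][G,\beta]-[F,\beta][G,\alpha]\big).
\end{align*}
By the cyclic invariance of the trace,
\begin{align*}
T_1&=-\tr\big(\alpha([F,\partial_yG]+[\partial_yF,G])\big)=-\tr\big(\alpha\,\partial_y[F,G]\big),\\
T_2&=\tr\big(\beta([\partial_xF,G]+[F,\partial_xG])\big)=\tr\big(\beta\,\partial_x[F,G]\big),\\
T_3&=-\tr\big(\alpha([F,[G,\beta]]-[G,[F,\beta]])\big)=-\tr\big(\alpha\,[[F,G],\beta]\big).
\end{align*}
All three vanish because $[F,G]=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
The ring $B\otimes_PK$ is Artinian local with residue field $L$. Let $\ell$ be its length. It has a filtration by ideals with $\ell$ quotients isomorphic to $L$. The ring $L\otimes_K\bar K$ is a product of copies of $\bar K$, one for each $K$-embedding $\phi\colon L\to\bar K$. Hence $B\otimes_P\bar K$ has a basis in which $z_1$ and $z_2$ act by upper triangular matrices $U'$ and $V'$, whose pairs of diagonal entries are the pairs $(\phi(z_1),\phi(z_2))$, each repeated $\ell$ times.

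Every $\phi$ commutes with $\partial_x$ and $\partial_y$, by the uniqueness of the extensions of these derivations. Lemma \ref{gauge} now gives
\[\omega(U,V)=\omega(U',V')=\ell\sum_\phi\phi\big(\partial_xz_1\,\partial_yz_2-\partial_yz_1\,\partial_xz_2\big)=\ell\,\tau(A).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
The derivation $\partial/\partial x$ extends to $R_\fn$, and by hypothesis it maps $JR_\fn$ into $JR_\fn+\fn R_\fn$. By the definition of $U$,
$$z_1e_j-\sum_iU_{ij}e_i\in JR_\fn .$$
We apply $\partial/\partial x$, which kills $z_1$ and all the $e_i$. This gives $\sum_i(\partial_xU_{ij})e_i=0$ in $B/\fn B$. Since the $e_i$ form a basis of $B/\fn B$, we get $\partial_xU_{ij}\in\fn P_\fn$. The proof for $V$ is the same.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p3}]
Call the automorphism $\sigma$. It has finite order and its eigenvalues lie in $k$, so every element of $J$ is a finite sum of eigenvectors that lie in $J$. We may therefore assume that $\sigma(f)=\chi f$ with $\chi\in k$. Since $\sigma$ acts trivially on $R/\fn R$, an eigenvector with eigenvalue different from $1$ lies in $\fn R$.

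If $\chi=1$, then $\sigma$ multiplies $\partial f/\partial x$ by $\zeta^{-1}\neq1$, so $\partial f/\partial x\in\fn R$.

If $\chi\neq1$, then $f=xf_1+yf_2$ with $f_1,f_2\in R$, and $\partial f/\partial x\equiv f_1$ modulo $\fn R$. We have $xf_1+yf_2=0$ in the free $P_\fn$-module $B_\fn$, so $f_1\in yB_\fn$. Thus $f_1$ is zero in $B/\fn B$, that is, $f_1\in J+\fn R$. This finishes the proof of Proposition \ref{p3}, and with it the proof of Theorem \ref{trace}.
\end{proof}

\section{Proof of Theorem \ref{intrinsic}}
In this section $R$ is a regular local ring containing a field, and $A=R/I$ is reduced and equidimensional. We may assume that $h=\operatorname{ht}I$ is positive. We identify the primes of $A$ with the primes of $R$ that contain $I$. We will use three known results.

\begin{enumerate}
\item[(i)] (\cite[\S2 and 3.6]{hh}) Let $D$ be an equidimensional local ring that has no embedded primes and has a canonical module $\omega_D$. The elements $f$ of the total quotient ring of $D$ for which $(D:_Df)$ lies in no prime of height at most $1$ form a ring, the $S_2$-ification of $D$. It is a finite $D$-module satisfying $S_2$, and it is isomorphic to $\Hom_D(\omega_D,\omega_D)$. If $D$ is complete and satisfies $S_2$, then its Hochster-Huneke graph is connected.
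\item[(ii)] (\cite{hh2}) The symbolic powers of $I$ satisfy $I^{(hr)}\subseteq I^r$ for all $r\geq 1$.
\item[(iii)] (The second vanishing theorem, \cite[2.9]{hl}) If $\dim R=n$, $\dim A\geq2$ and the punctured spectrum of $\widehat{\hat A^{sh}}$ is connected, then $H^{n-1}_I(R)=H^n_I(R)=0$.
\end{enumerate}

Let $A_r=R/I^{(r)}$, let $B_r$ be the $S_2$-ification of $A_r$, and let $M_r=B_r/A_r$. For $s\geq r$, the surjection $A_s\to A_r$ induces a surjection of total quotient rings with nilpotent kernel. By the description in (i), it maps $B_s$ into $B_r$. So the $B_r$ and the $M_r$ form inverse systems. We call an inverse system $\{N_r\}$ \emph{pro-zero} if for every $r$ there is $s\geq r$ such that $N_s\to N_r$ is zero.

\begin{proposition}\label{prozero}
If condition \textup{(a)} of Theorem \ref{intrinsic} holds, then $\{M_r\}$ is pro-zero.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{intrinsic}]
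Assume (a). By Proposition \ref{prozero} there is $s$ such that $M_s\to M_1$ is zero. Then the image of $B_s\to B_1$ is $A$, and its kernel is nilpotent. So $B=B_s$ satisfies (b).

Assume (b). Then $B$ is local and equidimensional, and $\omega_B=\Ext^h_R(B,R)$ satisfies $\Hom_B(\omega_B,\omega_B)\cong B$ by (i). Let $B'=B\oplus\omega_B$ be the trivial square-zero extension. It has the same reduction as $B$ and satisfies $S_2$. Its canonical module $\Hom_B(B',\omega_B)$ is freely generated over $B'$ by the projection onto $\omega_B$. This proves (c), and (c) trivially implies (b).

It remains to deduce (a) from (b). Let $\fp$ be a prime of $A$, and let $R'$ be the completion of the strict Henselization of the completion of $R_\fp$. The map $R_\fp\to R'$ is flat and $R'$ is regular, so its fibers are Cohen-Macaulay. Hence the complete equidimensional local ring $B\otimes_RR'$ satisfies $S_2$, and its graph is connected by (i). This is also the graph of $A\otimes_RR'$, which is a quotient of $B\otimes_RR'$ by a nilpotent ideal. Now (a) follows from Theorem \ref{zhang}.
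\end{proof}

\begin{proof}[Proof of Proposition \ref{prozero}]
We show by induction on $e=\dim A_\fp$ that $\{(M_r)_\fp\}$ is pro-zero for every prime $\fp$ of $A$. If $e\leq1$, then $(M_r)_\fp=0$. Let $e\geq2$. We localize everything at $\fp$ and drop the subscript, so that $\fp$ is the maximal ideal of $R$. Let $n=\dim R$.

Fix $r$. The supports of the images of the maps $M_s\to M_r$ form a descending chain of closed sets, which stabilizes. By induction, no prime other than $\fp$ lies in all of them. Therefore
$$(*)\qquad\text{for $s\gg r$, the image of $M_s\to M_r$ lies in $H^0_\fp(M_r)$.}$$
Since $B_r$ has depth at least $2$, there are isomorphisms $H^0_\fp(M_r)\cong H^1_\fp(A_r)$, compatible with the transition maps.

By (a) and Theorem \ref{zhang}, the graph of $\widehat{\hat A^{sh}}$ is connected. This ring is equidimensional of dimension at least $2$, so its punctured spectrum is connected. By (ii) and (iii),
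$$\varinjlim_r\Ext_R^{n-1}(A_r,R)=H^{n-1}_I(R)=0.$$
Each module in this direct system is finitely generated, so it maps to zero in a later one. By local duality $\{H^1_\fp(A_r)\}$ is pro-zero, and hence so is $\{H^0_\fp(M_r)\}$.

Given $r$, choose $r'$ such that $H^0_\fp(M_{r'})\to H^0_\fp(M_r)$ is zero. By $(*)$, applied to $r'$, the composite $M_s\to M_{r'}\to M_r$ is zero for large $s$.
\end{proof}

\section{Proofs of the Main Theorem and Theorem \ref{local}}
In this section $k$ is algebraically closed of characteristic $0$. Let $C$ be a smooth irreducible projective curve of genus $g$, and let $\cL$ be a line bundle on $C$ of degree at least $2g+1$. All positive powers of $\cL$ are very ample and have vanishing $H^1$. We fix a section $x\in H^0(\cL)$ whose divisor of zeros $D=p_1+\cdots+p_e$ is reduced. We then choose general sections
$$y\in H^0(\cL^{2m-1}),\qquad z_1,\dots,z_c\in H^0(\cL^m).$$
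They define a graded homomorphism $R\to\bigoplus_{j\geq0}H^0(\cL^j)$. Let $I$ be its kernel and let $A=R/I$. The sections $x$ and $y$ have no common zero, so $\bigoplus_j H^0(\cL^j)$ is a module-finite extension of $P=k[x,y]$. Hence so is $A$, and $\tau(A)$ is defined.

\begin{proposition}\label{embed}
The induced morphism $C\to\Proj R$ is a closed embedding into the smooth locus.
\end{proposition}

\begin{proposition}\label{nonzero}
$\tau(A)\neq0$.
\end{proposition}

\begin{proof}[Proof of the Main Theorem]
We use the embedding of Proposition \ref{embed}. Suppose that $J$ is homogeneous, $\sqrt J=I$ and $R/J$ is Cohen-Macaulay. Since
$$\deg z_1+\deg z_2=\deg x+\deg y,$$
the rational function $\tau(A)$ is homogeneous of degree $0$. By Theorem \ref{trace} it is regular at the origin, so it is a constant. By Proposition \ref{nonzero} it is a unit.

Let $\zeta$ be a primitive $m$-th root of unity, and let $\sigma$ be the automorphism of $R$ that multiplies $R_j$ by $\zeta^j$. Then $\sigma(x)=\zeta x$, $\sigma(y)=\zeta^{-1}y$, $\sigma(z_i)=z_i$ and $\sigma(J)=J$. This contradicts Theorem \ref{trace}(2).

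The last assertion follows because $I$ has height $c$, so $c$ forms generating $I$ up to radical would be a regular sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{embed}]
The open set $\{x\neq0\}$ of $\Proj R$ is an affine space with coordinates $y/x^{2m-1}$ and $z_i/x^m$. Its preimage is $C\setminus D$. Let $W\subset C\setminus D$ be a subscheme of length $2$. Since $\cL^j$ is very ample, the sections $f\in H^0(\cL^j)$ for which $f/x^j$ is constant on $W$ form a hyperplane. So the triples $(y,z_1,z_2)$ that fail to embed $W$ form a linear subspace of codimension $3$. The subschemes $W$ form a family of dimension $2$. Hence a general triple embeds all of them.

The points of $D$ map to the open set $\{yz_1\neq0\}$. This set is smooth, because $m$ and $2m-1$ are coprime. The functions $z_2/z_1$ and $xy/z_1^2$ are regular on it. For general sections the first takes distinct values at $p_1,\dots,p_e$, and the second is a local parameter of $C$ at each $p_i$.

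Thus the morphism is injective and unramified. Being proper, it is a closed embedding.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
Let $T$ be the complement of the vertex in $\Spec\bigoplus_jH^0(\cL^j)$, that is, the complement of the zero section in the total space of $\cL^{-1}$. The map $\pi=(x,y)\colon T\to\mathbb{A}^2\setminus\{0\}$ is finite. Consider the rational function
$$\theta=\frac{dz_1\wedge dz_2}{dx\wedge dy}$$
on $T$. Its trace under $\pi$ is a positive integer multiple of $\tau(A)$. We evaluate this trace at $(0,1)$.

Near $p\in D$ choose a local parameter $s$ on $C$ and a trivialization of $\cL$, with fiber coordinate $t$ on $T$. A section $f$ of $\cL^j$ is then the function $t^jf(s)$ on $T$. Writing a prime for $d/ds$, we have
\begin{align*}
dz_1\wedge dz_2&=m\,t^{2m-1}(z_1z_2'-z_2z_1')\,dt\wedge ds,\\
dx\wedge dy&=t^{2m-1}\big(xy'-(2m-1)yx'\big)\,dt\wedge ds.
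\end{align*}
The fiber of $\pi$ over $(0,1)$ consists of $2m-1$ points above each $p\in D$. Since $x(p)=0$ and $x'(p)y(p)\neq0$, the second formula shows that $\pi$ is \'etale at these points. So the trace of $\theta$ is regular at $(0,1)$, and its value there is the sum of the values of $\theta$ on the fiber. This sum is
$$(**)\qquad -m\sum_{i=1}^e\frac{(z_1z_2'-z_2z_1')(p_i)}{x'(p_i)\,y(p_i)}.$$
Since $\cL^m$ is very ample, the numerators are nonzero for general $z_1,z_2$. Since $H^1(\cL^{2m-1}(-D))=H^1(\cL^{2m-2})=0$, the values $y(p_1),\dots,y(p_e)$ can be prescribed arbitrarily. Hence $(**)$ is nonzero for general sections.
\end{proof}

\begin{example}\label{ex}
Let $R=k[x,y,u,v]$ with degrees $1,3,2,2$, and let $I$ be the kernel of
$$R\to k[a,b],\qquad x\mapsto a,\quad y\mapsto b^3,\quad u\mapsto ab,\quad v\mapsto b^2.$$
Take $z_1=u$ and $z_2=v$. Then $du\wedge dv=2b^2\,da\wedge db$, $dx\wedge dy=3b^2\,da\wedge db$ and $[L:K]=3$. So $\tau(A)=2$. As above, $I$ is not the radical of a homogeneous ideal with Cohen-Macaulay quotient.

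Over a field of characteristic $p>0$, the same ideal is generated up to radical by two homogeneous elements. The first is $y^2-v^3$, which says that $(v,y)=(b^2,b^3)$ for some $b$. The second is $u^2-x^2v$ if $p=2$ and $u^p-x^pyv^{(p-3)/2}$ if $p$ is odd, and it says that $(u-xb)^p=0$.
\end{example}

\begin{proof}[Proof of Theorem \ref{local}]
Let $R=k[[x,y,u,v]]$, and let $I$ be the kernel of the map $R\to k[[a,b]]$ given by the formulas of Example \ref{ex}. Again $\tau(R/I)=2$. Let $\sigma$ change the signs of $x$ and $y$. We identify $Q$ with $R^\sigma$ by $X=x^2$, $Y=y^2$, $Z=xy$. Then
$$Q/\fp=k[[X,u,v]]/(u^2-Xv)=k[[a^2,ab,b^2]],$$
so $\fp=I\cap Q$ is a prime of height $2$. The ideal $I$ is $\sigma$-stable, so it is generated by eigenvectors of $\sigma$. Their squares lie in $\fp$, hence $\sqrt{\fp R}=I$.

Since $Q$ is a direct summand of $R$, the module $H^i_\fp(Q)$ is a direct summand of $H^i_I(R)$. The latter vanishes for $i<2$ because $I$ has height $2$, and for $i>2$ by the second vanishing theorem.

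If $\fp=\sqrt{(f_1,f_2)}$, then $J=(f_1,f_2)R$ is a $\sigma$-stable complete intersection ideal with radical $I$. This contradicts Theorem \ref{trace}(2).

Now let $S=R[w]/(w^2-v)=k[[x,y,u,w]]$. On $V(IS)$ we have $w=\pm b$, so
$$V(\fp S)=V(u-xw,\ y-w^3)\cup V(u+xw,\ y+w^3).$$
Put $s_1=u-xw$, $s_2=y-w^3$, $q=y+w^3$ and $r=(u+xw)^3-4x^3q$. The two components are $V(s_1,s_2)$ and $V(q,r)$. Modulo $(s_1,s_2)$ we have $r\equiv(2xw)^3-8x^3w^3=0$, so $r=\alpha s_1+\beta s_2$ for some $\alpha,\beta\in S$. We use the known two equations for the minors of a $2\times3$ matrix with a zero entry (cf.\ \cite{bm}), namely
$$f_1=qs_1+\beta r,\qquad f_2=qs_2-\alpha r.$$
Since $s_2f_1-s_1f_2=r^2$, we get
\[V(f_1,f_2)=V(r,qs_1,qs_2)=V(s_1,s_2)\cup V(q,r)=V(\fp S).\qedhere\]
\end{proof}

We close with an application to curves in ordinary projective space. For $d\geq3$, let $I_d\subset k[x_0,x_1,x_2,x_3]$ be the ideal of the smooth rational curve
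$$C_d=\{(a^d:a^{d-1}b:ab^{d-1}:b^d)\}\subset\PP^3.$$
Singh and Walther \cite[\S3]{sw2} asked whether $I_4$ is the radical of an ideal with Cohen-Macaulay quotient. For every $\zeta$ with $\zeta^{d-2}=1$, the automorphism
$$\sigma_\zeta\colon(x_0,x_1,x_2,x_3)\mapsto(\zeta x_0,x_1,x_2,\zeta^{-1}x_3)$$
preserves $I_d$, since it is induced by $(a,b)\mapsto(\gamma a,\gamma^{1-d}b)$ with $\gamma^d=\zeta$. Every bihomogeneous ideal is stable under $\sigma_\zeta$. So the next theorem strengthens the result of Thoma \cite{t} quoted in the introduction: a single automorphism of finite order replaces the two-dimensional torus, and Cohen-Macaulay ideals replace complete intersections.

\begin{theorem}\label{proj}
Let $d\geq3$, and let $J\subset k[x_0,x_1,x_2,x_3]$ be an ideal, not necessarily homogeneous, with radical $I_d$ and with Cohen-Macaulay quotient. Then $J$ is not stable under $\sigma_\zeta$ for any $\zeta\neq1$. Moreover, every set of generators of $J$ has a member in which some monomial $x_0x_1^ix_2^j$ occurs, and a member in which some monomial $x_3x_1^ix_2^j$ occurs.
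\end{theorem}

\begin{proof}
Take $(x,y,z_1,z_2)=(x_0,x_3,x_1,x_2)$. On the cone over $C_d$ we have
$$dx_1\wedge dx_2=d(d-2)(ab)^{d-1}\,da\wedge db,\qquad dx_0\wedge dx_3=d^2(ab)^{d-1}\,da\wedge db,$$
and $[L:K]=d$. Hence $\tau(A)=d-2\neq0$, and the first assertion follows from Theorem \ref{trace}(2).

If no monomial $x_0x_1^ix_2^j$ occurs in a generator $f$, then $\partial f/\partial x_0\in(x_0,x_3)$. If this held for all the generators, then by the Leibniz rule $\partial/\partial x_0$ would map $J$ into $J+(x_0,x_3)$, contrary to Theorem \ref{trace}(1). The statement about $x_3$ follows by symmetry.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bm} M. Barile and A. Macchia, \emph{On determinantal ideals and algebraic dependence}, Comm. Algebra \textbf{47} (2019).

\bibitem{chww} G. Corti\~nas, C. Haesemeyer, M. Walker and C. Weibel, \emph{The $K$-theory of toric varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3325--3341.

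\bibitem{d} V. Djaljapayan, \emph{Smooth rational quartics and set-theoretic complete intersections}, arXiv:2612.26121.

\bibitem{h1} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. \textbf{84} (1962), 497--508.

\bibitem{h2} R. Hartshorne, \emph{Complete intersections in characteristic $p>0$}, Amer. J. Math. \textbf{101} (1979), 380--383.

\bibitem{hh} M. Hochster and C. Huneke, \emph{Indecomposable canonical modules and connectedness}, Contemp. Math. \textbf{159} (1994), 197--208.

\bibitem{hh2} M. Hochster and C. Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. \textbf{147} (2002), 349--369.

\bibitem{hl} C. Huneke and G. Lyubeznik, \emph{On the vanishing of local cohomology modules}, Invent. Math. \textbf{102} (1990), 73--93.

\bibitem{kt} A. Katsabekis and A. Thoma, \emph{Specializations of multigradings and the arithmetical rank of lattice ideals}, arXiv:0811.3830.

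\bibitem{li} J. Lipman, \emph{Residues and traces of differential forms via Hochschild homology}, Contemp. Math. \textbf{61}, Amer. Math. Soc., 1987.

\bibitem{l1} G. Lyubeznik, \emph{Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra)}, Invent. Math. \textbf{113} (1993), 41--55.

\bibitem{l3} G. Lyubeznik, \emph{On some local cohomology invariants of local rings}, Math. Z. \textbf{254} (2006), 627--640.

\bibitem{m} T. T. Moh, \emph{Set-theoretic complete intersections}, Proc. Amer. Math. Soc. \textbf{94} (1985), 217--220.

\bibitem{n} H. Nakajima, \emph{Lectures on Hilbert schemes of points on surfaces}, University Lecture Series \textbf{18}, Amer. Math. Soc., 1999.

\bibitem{sw1} A. K. Singh and U. Walther, \emph{On the arithmetic rank of certain Segre products}, Contemp. Math. \textbf{390} (2005), 147--155.

\bibitem{sw2} A. K. Singh and U. Walther, \emph{Local cohomology and pure morphisms}, Illinois J. Math. \textbf{51} (2007), 287--298.

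\bibitem{t} A. Thoma, \emph{On set theoretic complete intersections in $\PP^3$}, Manuscripta Math. \textbf{70} (1991), 261--266.

\bibitem{z} W. Zhang, \emph{On the highest Lyubeznik number of a local ring}, Compos. Math. \textbf{143} (2007), 82--88.

\end{thebibliography}

\end{document}
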